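\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\gm}{\mathfrak m}
\newcommand{\ga}{\mathfrak a}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}

\begin{document}
\title[Locally free limits]{Locally free limits for families of vector bundles on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{vector bundles, reflexive sheaves, elementary transformations, valuative criteria}
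\subjclass[2020]{14J60, 14D20, 14D23}

\begin{abstract}
We prove that every vector bundle on the generic fibre of a smooth projective family of surfaces over a discrete valuation ring extends to a vector bundle on the total space after a finite extension of the base field. No blowing up is needed. Over an algebraically closed residue field we determine exactly when the base change can be avoided. The only obstruction occurs in rank two and takes values in $\Z/2$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a smooth projective curve every one parameter family of vector bundles has a limit which is again a vector bundle. On a surface, Langton's theorem provides a semistable torsion free limit for a family of semistable bundles \cite{Langton}, \cite[Section 2.B]{HL}. This limit usually has singular points, and if it is slope-stable there is no other semistable limit to choose from. There are however infinitely many unstable limits, and the question arises whether one of them is always locally free. In the language of moduli, one asks whether the stack of all vector bundles on a surface satisfies the existence part of the valuative criterion. In arithmetic language, one asks whether a vector bundle on a surface with good reduction has itself potentially good reduction.

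Two weaker statements are known. The bundle extends after blowing up the total space along a subscheme of the special fibre \cite{RG}, which in general destroys the smoothness of the family. It also extends near any given point of the special fibre, by a theorem of Gabber \cite[Chapter I]{Gabber}, see also \cite{Swan}. But a reflexive extension is determined by its stalk at the generic point of the special fibre, so different local solutions cannot be glued, and a change which removes one singular point tends to create many others. To our knowledge the global question has not been answered even for rank two bundles on $\PP^2$, whose degenerations to unstable bundles were studied by Str\o mme \cite{Stromme}.

In this paper we answer the question affirmatively. Section \ref{sec:lengths} describes the effect of an elementary transformation on the singularities of a reflexive sheaf of rank two. In Section \ref{sec:two} we prove Theorem \ref{thm:two}: over an infinite residue field, and after extracting a square root of the uniformizer, a rank two bundle on the generic fibre of a smooth projective family of any dimension extends to a vector bundle outside codimension four. For surfaces this settles rank two. Higher ranks are easier, since general position applies, and are treated in Section \ref{sec:higher}. The valuative criterion for all ranks and all discrete valuation rings is Theorem \ref{thm:valuative}. Finally, Theorem \ref{thm:criterion} says exactly when the square root is needed, for algebraically closed residue fields. This happens if and only if the Chern classes satisfy a parity condition and the singularities of a reflexive extension have odd total length. On $\PP^2$ the parity condition is that $c_1$ be odd and $c_2$ even.

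The proofs run Langton's algorithm towards greater instability, with the length of the singularities in place of the slope. That this length can be lowered locally is the content of Gabber's theorem, and the idea of doing so by passing to submodules is found in \cite{Gabber} and \cite{Swan}. We need it to happen under \emph{general} global transformations. For this we use the termination argument of \cite{Langton}, in which two exact sequences stabilize and a limit is taken over the completion, cf.\ \cite[Section 2.B]{HL}, \cite[Section 3]{Toma}. One is left with two adjacent extensions whose singular sets are disjoint. The main new step combines them into a single locally free extension. Without base change its role is played by the divisibility of the Jacobian of an auxiliary curve.

We do not settle the corresponding question for rank two bundles on threefolds. There, in characteristic zero, it is not even known whether the trivial bundle on $\PP^3$ has a non-trivial locally free limit, cf.\ \cite{MohanKumar}, \cite{Kumar}.

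\section{Elementary transformations and lengths}\label{sec:lengths}

Throughout, $R$ is a discrete valuation ring with uniformizer $t$, fraction field $K$ and residue field $k$, of arbitrary characteristics. Except in Theorem \ref{thm:valuative} and Example \ref{ex:reduction}, the field $k$ is assumed infinite. We fix a smooth projective $R$-scheme $X$ with geometrically connected fibres $X_K$ and $X_0$, and a very ample line bundle $\cO(1)$. We write $\Pi$ for the set of points of $X_0$ which have codimension three in $X$. If the fibres are surfaces, these are the closed points of $X_0$. For the basic properties of reflexive sheaves we refer to \cite[Section 1]{Hartshorne}.

\begin{Def}
A \emph{model} of a vector bundle $E$ on $X_K$ is a reflexive coherent sheaf $F$ on $X$ together with an isomorphism $F_K\cong E$. We put $\overline F:=F/tF$ and denote by $G(F)$ the reflexive hull of this torsion free sheaf on $X_0$.
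\end{Def}

Models exist. As $X$ is regular, a model is locally free outside a closed subset of $X_0$ of codimension at least three in $X$. This subset contains only finitely many points of $\Pi$, which we call the \emph{singular points} of $F$.

For $p\in\Pi$ we write $(A,\gm)$ for the local ring $\cO_{X,p}$ and $B:=A/tA$. The $A$-module $F_p$ has depth at least two, hence projective dimension at most one, and the $B$-module $G(F)_p$ is free. We set
\[
\ell_p(F):=\length\Ext^1_A(F_p,A)=\length H^2_\gm(F_p),\qquad
q_p(F):=\length\,(G(F)/\overline F)_p,
\]
the two expressions for $\ell_p$ being equal by local duality. Since $H^1_\gm(F_p)=0$, the module $(G(F)/\overline F)_p\cong H^1_\gm(\overline F_p)$ is the kernel of $t$ on $H^2_\gm(F_p)$. Thus $q_p\le\ell_p$, and each of these numbers vanishes if and only if $F_p$ is free. A singular point is \emph{simple} if $\ell_p(F)=1$, in which case $q_p(F)=1$.

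For the rest of this section $E$ has rank two.

\begin{Def}
A \emph{cosection} of a model $F$ is a homomorphism $\psi:G(F)\to L$ to a line bundle on $X_0$ which is surjective in codimension one. The associated \emph{elementary transformation} is
\[
F_\psi:=\Ker(F\to\overline F\xrightarrow{\ \psi\ }L).
\]
\end{Def}

By the depth lemma $F_\psi$ is again a model. We have $tF\subset F_\psi\subset F$ and $\det F_\psi=t\cdot\det F$. The kernel $N$ of $\psi$ is reflexive of rank one, so it is the line bundle $\det G(F)\otimes L^{-1}$. Define ideal sheaves $I,J\subset\cO_{X_0}$ by $\psi(\overline F)=IL$ and $\overline F\cap N=JN$. Both are trivial in codimension one. There are exact sequences
\begin{gather}
0\to JN\to\overline F\to IL\to0,\label{seq:1}\\
0\to IL\to\overline{F_\psi}\to JN\to0,\label{seq:2}
\end{gather}
where in the second $IL$ is identified with $tF/tF_\psi$ and $JN$ with $F_\psi/tF$. The surjection in \eqref{seq:2} extends to a cosection $\psi':G(F_\psi)\to N$ with kernel $L$. We call it the \emph{reverse} of $\psi$.

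For $p\in\Pi$ let $i_p$, $j_p$ and $z_p(\psi)$ be the lengths at $p$ of $\cO_{X_0}/I$, $\cO_{X_0}/J$ and $\Coker\psi$ respectively.

\begin{lemma}\label{lem:lengths}
With this notation
\begin{gather}
i_p+j_p=q_p(F)+z_p(\psi)=q_p(F_\psi)+z_p(\psi'),\label{eq:q}\\
\ell_p(F_\psi)=\ell_p(F)+i_p-j_p.\label{eq:l}
\end{gather}
\end{lemma}

\begin{proof}
We work with stalks at $p$ and trivialize all line bundles. The first equality in \eqref{eq:q} follows from the exact sequence
\[
0\to N/JN\to G(F)/\overline F\to\psi(G(F))/IL\to0.
\]
The second is the same statement for $\psi'$, for which $I$ and $J$ are interchanged.

For \eqref{eq:l} apply $\Hom_A(-,A)$ to $0\to F_\psi\to F\to I\to0$. We have $\Ext^1_A(I,A)\cong\Hom_B(I,B)=B$ and $\Ext^2_A(I,A)\cong\Ext^2_B(B/I,B)$. Hence there is an exact sequence
\[
0\to F_\psi^\vee/F^\vee\to B\to\Ext^1_A(F,A)\to\Ext^1_A(F_\psi,A)\to\Ext^2_B(B/I,B)\to0.
\]
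The last term has length $i_p$. The wedge product identifies $F^\vee$ with $F$ and $F_\psi^\vee$ with $t^{-1}F_\psi$, as may be checked in codimension one. So the first term is an ideal of finite colength in $B$ which is isomorphic to $F_\psi/tF\cong J$. The colength of such an ideal is its colength in its double dual, and therefore equals $j_p$. Taking lengths gives \eqref{eq:l}.
\end{proof}

\begin{lemma}\label{lem:rules}
Let $F$ be a model and $p\in\Pi$.
\begin{enumerate}
\item If $F_p$ is free, then $J_p=B$ and $\ell_p(F_\psi)=z_p(\psi)$ for every cosection $\psi$.
\item If $q_p(F)=\ell_p(F)$ and $\psi(\overline F)_p=L_p$, then $F_\psi$ is free at $p$.
\item There is a line $\lambda_p(F)$ in the plane $G(F)^\vee\otimes\kappa(p)$ such that $i_p\le j_p$ for every cosection $\psi$ whose value at $p$ lies outside $\lambda_p(F)$. For such $\psi$ one has $z_p(\psi)=0$ and $\ell_p(F_\psi)\le\ell_p(F)$. If moreover $p$ is simple, then $i_p=0$, $j_p=1$ and $F_\psi$ is free at $p$.
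\end{enumerate}
\end{lemma}

\begin{proof}
The first two assertions follow at once from Lemma \ref{lem:lengths}. For the third, note that $i_p$ and $j_p$ make sense for any surjection $G(F)_p\to B$, and that their sum is $q_p(F)$. Suppose that two surjections form a basis of $G(F)_p^\vee$. Then their kernels generate $G(F)_p$, and hence $(G(F)/\overline F)_p$. So the two numbers $j_p$ add up to at least $q_p(F)$, and one of the two surjections satisfies $i_p\le j_p$. Thus the values at $p$ of all surjections with $i_p>j_p$ lie on one line. The remaining statements follow from \eqref{eq:q} and \eqref{eq:l}.
\end{proof}

We shall use the following standard facts on general position. Let $W$ be a finite dimensional affine space of sections of a vector bundle of rank $\rho$ on a smooth variety over an infinite field. If the differences of elements of $W$ generate the bundle, then the zero scheme of a general element of $W$ is empty or of codimension $\rho$. If they generate its first jets, then this zero scheme is also smooth. Both statements follow from a dimension count on the incidence variety and hold in every characteristic.

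By a \emph{general cosection} of $F$ we mean a general element $\psi\in H^0(X_0,G(F)^\vee\otimes L)$, where $L=\cO_{X_0}(m)$ and $m$ is sufficiently large. It is indeed a cosection, and $z_p(\psi)\le1$ for all $p\in\Pi$. We may require its values at finitely many given points to avoid finitely many given lines, since each such condition excludes a proper subspace of sections. We always require it to avoid $\lambda_p(F)$ at the singular points of $F$. We also take $m$ so large that
\[
L\otimes N^{-1}\cong\cO_{X_0}(2m)\otimes\det G(F)^{-1}
\]
is globally generated and has vanishing $H^1$. By Lemma \ref{lem:rules}, a general cosection has the following property at every $p\in\Pi$:
\begin{equation}\label{eq:simple}
\ell_p(F)\le1\quad\Longrightarrow\quad\ell_p(F)+\ell_p(F_\psi)\le1.
\end{equation}

\section{Families of rank two}\label{sec:two}

In this section the fibres of $X$ may have any dimension. We put $R':=R[u]/(u^2-t)$. This is a discrete valuation ring with uniformizer $u$ and residue field $k$. We denote its fraction field by $K'$.

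\begin{thm}\label{thm:two}
Let $E$ be a vector bundle of rank two on $X_K$. Then $E_{K'}$ has a model on $X_{R'}$ which is locally free outside a closed subset of codimension at least four. In particular, if the fibres of $X$ are surfaces, then $E_{K'}$ extends to a vector bundle on $X_{R'}$.
\end{thm}

The first part of the proof does not use the base change and will be needed again in Section \ref{sec:criterion}, so we state it separately.

\begin{prop}\label{prop:simple}
Every vector bundle of rank two on $X_K$ has a model on $X$ all of whose singular points are simple.
\end{prop}

\begin{proof}
Let $F^0$ be any model and let $S$ be its set of singular points. We construct models $F^0\supset F^1\supset\dots$ by putting $F^{n+1}:=(F^n)_{\psi_n}$, where $\psi_n$ is a general cosection of $F^n$ subject to two conditions at each $p\in S$. Its value at $p$ must lie outside $\lambda_p(F^n)$ and, for $n\ge1$, it must not be a multiple of the value of $\psi'_{n-1}$. By \eqref{eq:simple} we have $\ell_p(F^n)\le1$ for all $n$ and all $p\in\Pi\setminus S$. As $S$ is finite, it suffices to prove the following.

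\begin{claim}
For each $p\in S$ the sheaf $F^n$ is free at $p$ for all large $n$.
\end{claim}

We pass to stalks at $p$, and denote by $L_n,N_n,I_n,J_n$ the objects attached to $\psi_n$. By Lemma \ref{lem:rules}(3) the sequence $\ell_p(F^n)$ is non-increasing and $z_p(\psi_n)=0$. By \eqref{eq:q},
\[
q_p(F^{n+1})=q_p(F^n)-z_p(\psi_n').
\]
After dropping finitely many terms we may therefore assume that $\ell_p(F^n)$ and $q:=q_p(F^n)$ are independent of $n$. Then every $\psi'_n$ is surjective at $p$, and by Lemma \ref{lem:lengths} all the ideals $I_n$ and $J_n$ have colength $q/2$. We must show that $q=0$.

For $n\ge1$ the cosections $\psi_n$ and $\psi'_{n-1}$ form a basis of $G(F^n)^\vee$. Hence $\psi_n$ maps $L_{n-1}=\Ker\psi'_{n-1}$ isomorphically onto $L_n$. It carries the submodule $I_{n-1}L_{n-1}=tF^{n-1}/tF^n$ of $\overline{F^n}$ into $I_nL_n=F^n/F^{n+1}$. Since the colengths agree, it carries the first onto the second. This means that $F^n=F^{n+1}+tF^{n-1}$. Using $tF^n\subset F^{n+1}$, we obtain by induction
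\begin{equation}\label{eq:lift}
F^n=F^{n+1}+t^nF^0\qquad(n\ge1).
\end{equation}

Now replace $A$ and all the modules by their completions, and let $M:=\bigcap_nF^n$. Given $a_1\in F^1$, equation \eqref{eq:lift} yields elements $a_n\in F^n$ with $a_{n+1}-a_n\in t^nF^0$. Their limit is congruent to $a_n$ modulo $t^nF^0\subset F^n$ for every $n$, so it lies in $M$. Thus $F^1=M+tF^0$. In particular the image of $M$ in $\overline{F^0}$ is $J_0N_0$.

On the other hand, the wedge product of two elements of $F^n$ lies in $t^n\det F^0$. So it vanishes on $M$, and $M$ has rank one. The saturation of $M$ in $F^0$ is reflexive of rank one. As $A$ is factorial, it is free, with a generator $w$ say. The class $\overline w\in\overline{F^0}$ satisfies $J_0N_0\subset B\overline w$. Since $N_0$ is saturated in $G(F^0)$, it contains $\overline w$. Since $J_0$ has finite colength, it lies in no proper principal ideal of $B$, so $\overline w$ generates $N_0$. Hence $N_0\subset\overline{F^0}$, that is $J_0=B$, and $q=0$. This proves the Claim and the Proposition.
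\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $F$ be a model with only simple singular points and let $\psi$ be a general cosection of $F$. We view sheaves on $X_{R'}$ as $\cO_X$-modules with an action of $u$, and put
\[
H:=F_\psi\oplus uF\ \subset\ F\oplus uF=F\otimes_RR'.
\]
Since $tF\subset F_\psi\subset F$, this subsheaf is stable under $u$. Its generic fibre is $E_{K'}$. Depth and local cohomology at points of $X_0$ may be computed over $\cO_X$. Therefore $H$ is a model of $E_{K'}$, and by \eqref{eq:simple}
\[
\ell_p(H)=\ell_p(F_\psi)+\ell_p(F)\le1\qquad(p\in\Pi).
\]
Its special fibre is a direct sum:
\[
H/uH=F_\psi/tF\ \oplus\ F/F_\psi=JN\oplus IL,\qquad G(H)=N\oplus L.
\]

Choose $g\in H^0(X_0,L\otimes N^{-1})$ which vanishes at no singular point of $F_\psi$, and consider the surjective cosection
\[
\chi:=(g,1):N\oplus L\to L.
\]
It maps $H/uH$ onto $gJN+IL$. We claim that the elementary transformation $H_\chi$, formed over $R'$, is free at every $p\in\Pi$. If $H$ is free at $p$, this is Lemma \ref{lem:rules}(1). If $p$ is a singular point of $F$, then $I_p=B$ by Lemma \ref{lem:rules}(3). If $p$ is a singular point of $F_\psi$, then $F_p$ is free, so $J_p=B$, and $g$ is a unit at $p$. In both cases $p$ is a simple singular point of $H$ at which $\chi$ maps $H/uH$ onto $L$, and Lemma \ref{lem:rules}(2) applies. Thus the locus where $H_\chi$ is not locally free contains no point of codimension at most three.
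\end{proof}

\section{Families of higher rank}\label{sec:higher}

From now on the fibres of $X$ are surfaces. In rank at least three a general cosection has no zeros, and no base change is required.

\begin{prop}\label{prop:higher}
Every vector bundle of rank $r\ne2$ on $X_K$ extends to a vector bundle on $X$.
\end{prop}

\begin{proof}
Models of rank one are invertible, so let $r\ge3$. Let $F$ be a model and $S$ its set of singular points. Let $\mu(F)$ be the maximum over $p\in\Pi$ of the minimal number of generators of $\Ext^1_A(F_p,A)$. At each point this is the number of relations in a minimal presentation of $F_p$. Supposing $\mu(F)>0$, we construct a model $F''$ with $\mu(F'')<\mu(F)$.

For large $m$ there is a section $v$ of $F(m)$ whose value in every fibre is non-zero. Indeed, take an $R$-linear combination of $d$ generating sections. As $r>2$, it is enough that the vector of coefficients lie in a certain dense open subset of $K^d$ and its reduction in a certain dense open subset of $k^d$. Both conditions can be met, since each coset of $tR^d$ is Zariski dense in $K^d$. We obtain an exact sequence
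\[
0\to\cO_X(-m)\to F\to Q\to0
\]
with $Q$ locally free outside $S$. At $p\in S$ the section $v$ is one of a minimal set of generators of $F_p$. So $Q_p$ has a free resolution of length one with at most $\mu(F)$ relations.

Choose $e\ge1$ such that $t^e$ annihilates the finite length sheaf $\mathcal Ext^1(Q,\cO_X)$. Let $F'$ be the push-out of the above sequence along multiplication by $t^e$ on $\cO_X(-m)$. Locally $F'\cong\cO_X\oplus Q$. Hence $F'$ is a model which is locally free outside $S$, with $\mu(F')\le\mu(F)$, and $T:=\mathcal Ext^1(F',\cO_X)$ is annihilated by $t^e$. The connecting homomorphism
\[
\delta:\mathcal Hom(F',\cO_X/t^e)\to T
\]
is therefore surjective.

Let $\chi:F'\to(\cO_X/t^e)(m')$ be a general homomorphism, with $m'$ large. It is surjective on $X_0\setminus S$ because $r>2$. It is surjective at each $p\in S$ because $F'_p$ has a free summand. Moreover $\delta(\chi)\notin\gm T_p$ whenever $T_p\ne0$. Since $\cO_X/t^e$ has projective dimension one, $F'':=\Ker\chi$ is a model which is locally free outside $S$. The long exact sequence of Ext gives $\Ext^1_A(F''_p,A)\cong T_p/A\,\delta(\chi)$ for $p\in S$. Thus $\mu(F'')<\mu(F)$.
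\end{proof}

\section{Application to the stack of vector bundles}\label{sec:application}

We can now answer the question of the Introduction. Here the residue field is arbitrary.

\begin{thm}\label{thm:valuative}
Let $X$ be a smooth projective scheme over a discrete valuation ring $R$ whose fibres are geometrically connected surfaces, and let $E$ be a vector bundle on $X_K$. Then there are a finite extension $K'$ of $K$ and a discrete valuation ring $R'$ with fraction field $K'$, dominating $R$, such that $E_{K'}$ extends to a vector bundle on $X_{R'}$. If $k$ is infinite, one may take $R'=R[\sqrt t\,]$.

In other words, the stack of vector bundles on a smooth projective family of surfaces satisfies the existence part of the valuative criterion for discrete valuation rings.
\end{thm}

\begin{proof}
For infinite $k$ this follows from Theorem \ref{thm:two} and Proposition \ref{prop:higher}. In general we apply these results over the strict henselization $R^{sh}$, which has uniformizer $t$ and infinite residue field. The ring $R^{sh}$ is the filtered union of local rings $R_1$ of \'etale $R$-algebras. The vector bundle obtained over $R^{sh}[\sqrt t\,]$ and the identification of its generic fibre are of finite presentation. So they are defined over some $R':=R_1[\sqrt t\,]$.
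\end{proof}

\begin{Ex}\label{ex:reduction}
Let $Y$ be a smooth projective geometrically connected surface over a $p$-adic field which has a smooth projective model. Then every vector bundle $E$ on $Y$ extends to this model after a finite extension of the field. In particular every projective bundle $\PP(E)$ over $Y$ has potentially good reduction.
\end{Ex}

\begin{Ex}\label{ex:plane}
Let $k$ be algebraically closed and define $F$ on $\PP^2_R$ by
\[
0\to\cO(-2)\xrightarrow{\ (x_1,\ x_2^2+x_0x_2,\ x_0x_2+tx_0^2)\ }\cO(-1)\oplus\cO^{\oplus2}\to F\to0.
\]
The three forms vanish simultaneously only at the point $(1:0:0)$ of the special fibre, and there they generate the maximal ideal. So $F$ is a model of a rank two bundle $E$ with $c_1=1$ and $c_2=2$, and it has exactly one singular point, which is simple. Modulo $t$ the forms have no relation in degree two. Hence $H^0(G(F)(-1))=H^0(G(F)^\vee)=0$, and $\overline F$ is slope-stable. It is therefore the limit given by Langton's theorem, and it is not locally free. By Theorem \ref{thm:two} a locally free limit exists over $R[\sqrt t\,]$. By Theorem \ref{thm:criterion} below none exists over $R$.
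\end{Ex}

\section{A criterion for extension without base change}\label{sec:criterion}

In this section $k$ is algebraically closed, the fibres of $X$ are surfaces and $E$ has rank two. For a model $F$ we put
\[
\ell(F):=\sum_{p\in\Pi}\ell_p(F),\qquad c_1:=\det\overline F\in\Pic X_0,\qquad c_2:=\deg c_2(\overline F).
\]

\begin{lemma}\label{lem:parity}
Up to multiplication by a power of $t$, any two models of $E$ are joined by a finite chain of elementary transformations. The classes $c_1$ and $c_2$ depend only on $E$. For every cosection $\psi:G(F)\to L$ we have
\begin{equation}\label{eq:parity}
\ell(F_\psi)\equiv\ell(F)+c_2+L\cdot(L+c_1)\pmod2.
\end{equation}
\end{lemma}

\begin{proof}
A reflexive sheaf is the intersection of its stalks in codimension one. So a model $F$ is determined by the lattice $F_\eta$ over the discrete valuation ring $\cO_{X,\eta}$, where $\eta$ is the generic point of $X_0$. After scaling, one of two given lattices contains the other, and they are joined by a chain of inclusions of colength one. A sublattice of colength one in $F_\eta$ determines a torsion free quotient of $\overline F$ of rank one, hence a cosection $\psi$, and it is the stalk of $F_\psi$. This proves the first assertion. The second follows from \eqref{seq:1} and \eqref{seq:2}. Finally, \eqref{seq:1} gives
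\[
\sum_p(i_p+j_p)=\deg c_2(\overline F\otimes L^{-1})=c_2-c_1\cdot L+L^2,
\]
and \eqref{eq:parity} follows from \eqref{eq:l}.
\end{proof}

We say that $E$ is \emph{of even type} if $c_2$ is even and $L\cdot(L+c_1)$ is even for every $L\in\Pic X_0$. For $X_0=\PP^2$ this means that $c_1$ is odd and $c_2$ is even. If $E$ is of even type, the Lemma shows that
\[
\varepsilon(E):=\ell(F)\bmod2
\]
does not depend on the model $F$.

We need one more local computation. Call $p$ a \emph{double point} of $F$ if $F_p$ has generators $f_1,f_2,f_3$ subject to the single relation
\begin{equation}\label{eq:double}
x^2f_1+yf_2+tf_3=0,
\end{equation}
where $x,y,t$ is a regular system of parameters of $A$. Put $\ga:=(x^2,y)B$. Then $G(F)_p$ has a basis $e_1,e_2$ with $\overline f_1=ye_1$, $\overline f_2=-x^2e_1$ and $\overline f_3=e_2$. Thus $\overline F_p=\ga e_1\oplus Be_2$ and $q_p(F)=\ell_p(F)=2$.

\begin{lemma}\label{lem:double}
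Let $p$ be a double point of $F$, and let $\psi$ be a cosection with $\psi(e_1)\equiv1$ and $\psi(e_2)\equiv x$ modulo $\gm^2$ in some trivialization of $L$. Then $p$ is a double point of $F_\psi$.
\end{lemma}

\begin{proof}
We first normalize the presentation. Lift $\psi(e_2)$ to an element $x'=\alpha x+\beta y$ of $A$ with $\alpha$ a unit. Then $(x'^2,y)=(x^2,y)$. So after an invertible change of $f_1,f_2$ we may replace $x$ by $x'$ in \eqref{eq:double} and assume that $\psi(f_3)=x$. The elements $\psi(f_1),\psi(f_2)$ generate $\ga$ and form a syzygy of $x^2,y$. They are therefore a unit multiple of $y,-x^2$. Rescaling $f_1,f_2$ and replacing $t$ by a unit multiple, we keep \eqref{eq:double} and obtain
\[
\psi(f_1)=y,\qquad\psi(f_2)=-x^2,\qquad\psi(f_3)=x.
\]

The kernel of the corresponding map $A^3\to B$ is generated by
\[
g_1=f_2+xf_3,\qquad g_2=xf_1-yf_3,\qquad h_1=tf_1,\qquad h_3=tf_3,
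\]
with the single relation $tg_2-xh_1+yh_3=0$. The module $(F_\psi)_p$ is its quotient by the left hand side of \eqref{eq:double}, which equals $xg_2+yg_1+h_3$. Eliminating $h_3$ and putting $g_3:=h_1+yg_2$, we find that $(F_\psi)_p$ is generated by $g_1,g_2,g_3$ with the single relation
\[
y^2g_1+xg_3-tg_2=0.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:criterion}
Let $X$ be a smooth projective family of surfaces with geometrically connected fibres over a discrete valuation ring with algebraically closed residue field. A vector bundle $E$ of rank two on $X_K$ fails to extend to a vector bundle on $X$ if and only if $E$ is of even type and $\varepsilon(E)=1$.
\end{thm}

\begin{proof}
A locally free model has $\ell=0$, so a bundle of even type with $\varepsilon(E)=1$ does not extend. Suppose now that $E$ is not of even type, or that $\varepsilon(E)=0$.

By Proposition \ref{prop:simple} there is a model $F$ whose set $\Gamma$ of singular points consists of simple points, so that $\ell(F)=|\Gamma|$. We may assume that
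\[
|\Gamma|\equiv M\cdot(M+c_1)\pmod2
\]
for some $M\in\Pic X_0$. This is clear if $|\Gamma|$ is even, or if the right hand side takes odd values. Otherwise our hypothesis forces $c_2$ to be odd. Then a general elementary transformation changes the parity of $|\Gamma|$ by \eqref{eq:parity}, and keeps all singular points simple by \eqref{eq:simple}.

By Bertini's theorem there is, for large $n$, a smooth connected curve $C\in|M\otimes\cO(2n)|$ containing $\Gamma$. Let $c\in H^0(\cO_{X_0}(C))$ be its equation. We have
\begin{equation}\label{eq:curve}
|\Gamma|\equiv C\cdot(C+c_1)\pmod2.
\end{equation}

\begin{claim}\label{claim:double}
The bundle $E$ has a model all of whose singular points are double points.
\end{claim}

Let $\psi:G(F)\to L=\cO(m)$ be a general cosection, with $m$ large also in terms of $C$. Its zero scheme $Z$ is finite, reduced and disjoint from $C$. The model $F':=F_\psi$ is singular exactly at $Z$, and these singular points are simple. By Lemma \ref{lem:rules} we have $I=I_Z$ and $J=I_\Gamma$. Taking reflexive hulls in \eqref{seq:2}, and noting that $F'$ is free along $\Gamma$, we get an exact sequence
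\[
0\to L\xrightarrow{\ s\ }G(F')\xrightarrow{\ \psi'\ }I_\Gamma N\to0.
\]
Put $P:=L(C)\otimes N^{-1}$. As $m$ is large, $H^1(P)=H^1(P(-C))=0$.

We look for homomorphisms $\chi:G(F')\to L(C)$ with $\chi\circ s=c$. The obstruction is the product of $c$ with the class of the extension, an element of $\Ext^1(I_\Gamma N,L(C))$. Since $H^1(P)=0$, this group embeds into the sections of $\mathcal Ext^1(I_\Gamma N,L(C))$. That sheaf is annihilated by $I_\Gamma$, and $c$ vanishes on $\Gamma$. So $\chi$ exists, and we may alter it by $h\psi'$ for any $h\in H^0(P)$.

The restriction of $\psi'$ to $C$ has image $N|_C(-\Gamma)$, and its kernel is the saturation of $s(L|_C)$. Since $\chi|_C$ vanishes on $s(L|_C)$, we can write
\[
\chi|_C=\tau\circ\psi'|_C\qquad\text{with}\quad\tau\in H^0(C,P|_C(\Gamma)).
\]
At $p\in\Gamma$ the map $s$ vanishes, while $c$ vanishes only to first order. Hence $\chi$ is non-zero at $p$, and $\tau$ generates $P|_C(\Gamma)$ there. The restriction map $H^0(P)\to H^0(P|_C)$ is surjective. So by altering $\chi$ we may replace $\tau$ with any section of $P|_C(\Gamma)$ which has the same non-zero values on $\Gamma$.

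The degree of $P|_C(\Gamma)$ is $2L\cdot C-c_1\cdot C+C^2+|\Gamma|$, which is even by \eqref{eq:curve}. The group $\Pic^0(C)$ is divisible, so $P|_C(\Gamma)\cong\Theta^{\otimes2}$ for some line bundle $\Theta$. As $m$ is large, $\Theta(-\Gamma)$ is very ample and non-special. Choose square roots of the values of $\tau$ on $\Gamma$. The sections of $\Theta$ with these values form an affine space over $H^0(\Theta(-\Gamma))$. A general member $\theta$ has a reduced zero divisor $\Delta$ disjoint from $\Gamma$. We choose $\chi$ so that $\tau=\theta^2$.

We may still add $cg\psi'$ to $\chi$, where $g\in H^0(L\otimes N^{-1})$, without changing $\tau$. At $p\in Z$ the section $c$ is a unit and $\psi'$ maps $\overline{F'}$ onto $N$. So for general $g$ the map $\chi$ sends $\overline{F'}$ onto $L(C)$ at every point of $Z$. By Lemma \ref{lem:rules}(2) the model $F'_\chi$ is free along $Z$.

Since $\chi\circ s=c$, the zeros of $\chi$ lie on $C$, and they are exactly the points of $\Delta$. Thus $F'_\chi$ is locally free outside $\Delta$. At $p\in\Delta$ let $x,y\in A$ be lifts of $\theta$ and $c$. Then $x,y,t$ is a regular system of parameters, $F'_p$ is free, and $\chi$ is given in a suitable basis by $(x^2,y)$. Hence $(F'_\chi)_p$ is isomorphic to the module of syzygies of $x^2,y,t$. By the Koszul complex it has the presentation \eqref{eq:double}. This proves Claim \ref{claim:double}.

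We change notation and let $F$ be a model as in the Claim, with set of singular points $\Delta$. For $L=\cO(m)$ with $m$ large, consider the homomorphisms $\psi:G(F)\to L$ whose first jets on $\Delta$ are those prescribed in Lemma \ref{lem:double}. They form a non-empty affine space whose differences generate first jets outside $\Delta$. A general member $\psi$ therefore has a finite reduced zero scheme $Z$ disjoint from $\Delta$. The model $F':=F_\psi$ has double points on $\Delta$, simple points on $Z$, and no other singular points.

The equality $q_p(F')=q_p(F)+z_p(\psi)$ now holds at every point: both sides are $2$ on $\Delta$, $1$ on $Z$ and $0$ elsewhere. By \eqref{eq:q} the reverse cosection $\psi'$ is surjective everywhere. So $G(F')$ is an extension of $N$ by $L$. It splits, because $H^1(L\otimes N^{-1})=0$.

Finally consider the surjective cosections
\[
\chi=(1,g):G(F')\cong L\oplus N\to L,\qquad g\in H^0(L\otimes N^{-1}).
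\]
Let $p$ be a singular point of $F'$. Whether $p$ is simple or double, we have $q_p(F')=\ell_p(F')$, and $\overline{F'}_p$ contains an element $(a,b)$ which is non-zero in $G(F')\otimes\kappa(p)$. Since $L\otimes N^{-1}$ is globally generated, $a+gb$ is a unit at $p$ for general $g$. We choose $g$ with this property at all singular points. By parts (1) and (2) of Lemma \ref{lem:rules}, the model $F'_\chi$ is locally free.
\end{proof}

\end{document}
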